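\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Int}{int}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}
\def\cX{{\mathcal X}}
\def\bV{{\mathbf V}}
\def\cOmega{\overline{\Omega}}
\def\eps{\varepsilon}

\begin{document}

\title{On Closing Up Convex Projective Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact properly convex projective manifold with strictly convex boundary, whose holonomy is defined over a totally real number field, is shown to embed, after removing a collar, in a closed properly convex manifold of the same dimension. If the fundamental group is hyperbolic, the closed manifold can be chosen strictly convex.

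Thus over these fields every torsion-free convex cocompact or Anosov group is a subgroup of a group that divides a convex domain. There are closed strictly convex manifolds whose fundamental groups contain infinite groups with property (T), and there are Zariski dense dividing groups that contain lattices of higher rank.
\end{abstract}

\maketitle

Geometric structures on manifolds with boundary are plentiful, while those on closed manifolds of high dimension are hard to find. The contrast is especially sharp in real projective geometry. A \emph{properly convex} manifold is a quotient $\Omega/\Gamma$, where $\Omega$ is a bounded convex open set in an affine patch and $\Gamma$ is a discrete torsion-free group of projective transformations. It is \emph{strictly convex} if $\partial\Omega$ contains no segment. When the quotient is closed, $\Gamma$ is said to \emph{divide} $\Omega$.

If a strictly convex boundary is allowed, the groups that occur are the \emph{convex cocompact} groups of Danciger, Gu\'eritaud and Kassel \cite{DGK}. They include every torsion-free group with an Anosov representation \cite{DGK,Zi}, and hence uniform lattices in all the simple Lie groups of rank one.

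The known closed manifolds are far more special. Cooper, Long and Tillmann \cite{CLT} showed that strictly convex manifolds share the Margulis lemma, the thick-thin decomposition and the finiteness theorems of real hyperbolic geometry. One would like to know how much larger this class really is. Riolo, Seppi and Slavich \cite{RSS} recently proved that no complex, quaternionic or octonionic hyperbolic lattice divides a convex domain. They observe that non-symmetric examples have essentially been made by surgery on, and deformation of, a hyperbolic manifold, and they ask whether there are examples of a different nature.

This paper shows that, subject to a condition on the field of definition, everything that happens in a manifold with strictly convex boundary also happens inside a closed manifold. Throughout, $K\subset\R$ is a totally real number field, $n\ge2$, and $\SL$ denotes matrices of determinant $\pm1$.

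\begin{theorem}[closing up---see \S\ref{regluing} and \S\ref{triangles}]\label{main}
Suppose $W$ is a compact properly convex $n$-manifold with nonempty strictly convex boundary and holonomy in $\SL(n+1,K)$. Let $W_0$ be a compact subset of the interior of $W$. Then $W_0$ embeds projectively in a closed properly convex $n$-manifold $M$ such that:
\begin{enumerate}
\item The holonomy group of $M$ contains that of $W$ and lies in $\SL(n+1,K)$.
\item If $\pi_1W$ is word hyperbolic, then $M$ is strictly convex.
\item $M$ is irreducible, and is either hyperbolic or has Zariski dense holonomy.
\end{enumerate}
\end{theorem}

There is no need to deform $W$, to pass to a finite cover, or to increase the dimension. The holonomy need not be integral, and nothing is assumed about its Galois conjugates.

\begin{corollary}[convex cocompact groups---see \S\ref{examples}]\label{cc}
Every torsion-free convex cocompact subgroup of $\SL(n+1,K)$ is contained in a group that divides a properly convex domain in $\R P^n$.
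\end{corollary}

\begin{corollary}[Anosov groups---see \S\ref{examples}]\label{anosov}
A torsion-free group with an Anosov representation into $\SL(d,K)$ is isomorphic to a quasiconvex subgroup of the fundamental group of a closed strictly convex manifold.
\end{corollary}

In particular, the uniform arithmetic lattices excluded by \cite{RSS} all occur, up to finite index, as subgroups. To our knowledge, every closed strictly convex manifold constructed so far has a fundamental group that acts properly on a real hyperbolic space or on a CAT(0) cube complex.

\begin{theorem}[property (T)---see \S\ref{examples}]\label{kazhdan}
For every $n\ge14$ there is a closed strictly convex $n$-manifold whose fundamental group contains a uniform lattice of $Sp(2,1)$. This fundamental group acts properly on no real hyperbolic space and on no CAT(0) cube complex.
\end{theorem}

The next result places the irreducible non-symmetric manifolds above all the others.

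\begin{theorem}[geodesic embedding---see \S\ref{examples}]\label{geodesic}
Every closed properly convex $(n-1)$-manifold $N$ with holonomy in $\SL(n,K)$ is a totally geodesic hypersurface in a closed irreducible properly convex $n$-manifold, which may be chosen strictly convex if $N$ is. In particular, some Zariski dense subgroup of $\SL(7,\R)$ divides a convex domain and contains a uniform lattice of $\SL(3,\R)$.
\end{theorem}

The hypothesis on the field is used to obtain arithmetic hyperbolic manifolds. We do not know whether it can be removed. The proof gives no bound on the volume of $M$.

Earlier constructions of closed convex manifolds use reflection groups, as in Kac and Vinberg \cite{KV}, Benoist \cite{B4} and Choi, Lee and Marquis \cite{CLM}, or bending and gluing, as in Johnson and Millson \cite{JM}, Kapovich \cite{Ka}, Ballas, Danciger and Lee \cite{BDL} and Blayac and Viaggi \cite{BV}. The last paper is the closest to Theorem \ref{geodesic}: it realizes certain products of a hyperbolic manifold and a circle as hypersurfaces. In hyperbolic geometry, Brooks \cite{Br} closes up convex cocompact $3$-manifolds after a small deformation, and Kolpakov, Reid and Slavich \cite{KRS} embed arithmetic manifolds as hypersurfaces.

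Our proof borrows the gluing of different arithmetic manifolds from Gromov and Piatetski-Shapiro \cite{GPS}. It borrows from Agol \cite{Ag} the plan of first solving linear gluing equations and then matching finite covers. Section \ref{closing} is a combination argument in the manner of Baker and Cooper \cite{BC}. The facts we need about special groups are stated in \S\ref{special}.

Here is the idea. The manifold $W$ carries a $C^1$, piecewise quadratic function which cuts it into hyperbolic polyhedra, and any closed manifold with such a function is convex. The function is chosen so that each of its singularities also occurs in a closed manifold, assembled from arithmetic pieces. The Brianchon--Gram relation shows that $W$ has the same polyhedra, counted with signs, as a combination of these local models. One then takes the closed manifolds apart and reassembles them around $W$, one stratum at a time. The obstruction at each step lies in a Burnside ring, and it vanishes after more closed manifolds are added.

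\section{Convex Manifolds and Splines}\label{splines}

Set $V=\R^{n+1}$. A properly convex domain $\Omega$ is regarded as a subset of the sphere $S^n$ of rays in $V$. The open cone over it is $\cC$, and $\SL(\Omega)$ is the subgroup of $\SL(V)$ preserving $\cC$. A \emph{compact properly convex manifold with strictly convex boundary} is a quotient $W=\Omega^+/\Gamma$ where:
\begin{itemize}
\item $\Omega^+$ is an open subset of $\cOmega$ containing $\Omega$;
\item every point of $\Omega^+\setminus\Omega$ is an extreme point of $\cOmega$;
\item $\Gamma\subset\SL(\Omega)$ acts freely, properly discontinuously and cocompactly on $\Omega^+$.
\end{itemize}

A power of Vinberg's characteristic function \cite{Vi} is a continuous, concave, $\SL(\Omega)$-invariant function $\psi:\overline\cC\to[0,\infty)$. It is homogeneous of degree one, is positive exactly on $\cC$, and has strictly convex level sets in $\cC$. If a linear function $f$ is positive on $\overline\cC\setminus0$, then the sets $\{\psi\ge1,\ f\le r\}$ are compact subsets of $\cC$. Hence
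\begin{equation}\label{proper}
f(\gamma x)\to\infty\quad\text{as }\gamma\to\infty\text{ in }\Gamma,\text{ locally uniformly in }x\in\cC.
\end{equation}

A \emph{spline} on an open cone in $V$ is a positive $C^1$ function $Q$ such that, locally, the cone is cut into finitely many polyhedral cones, on each of which $Q$ is a quadratic form of signature $(1,n)$. A \emph{spline manifold} has an atlas of charts in $S^n$ with transition maps in $\SL(V)$, together with a spline on the cone over each chart. The transition maps are required to preserve the splines.

\begin{proposition}[splines give convexity]\label{koszul}
A closed connected spline manifold $M$ is properly convex, and $\sqrt Q$ is concave on the cone over its universal cover.
\end{proposition}

\begin{proof}
We use a theorem of Koszul \cite{Ko}: if a closed affine manifold has a smooth closed $1$-form with positive definite covariant derivative, then its developing map is a diffeomorphism onto a convex set containing no line.

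The cones over the charts form an affine manifold $M\times\R_+$, whose quotient by $x\mapsto2x$ is closed. On the quotient $\phi=-\log Q$ is defined up to additive constants. It is $C^1$, and its Hessian is uniformly positive definite on the polyhedral pieces. Take a partition of unity $\rho_i$ subordinate to affine charts, branches $\phi_i$ of $\phi$, and mollifications $\phi_i'$. The closed form
$$d\phi+d\sum\rho_i(\phi_i'-\phi_i)$$
is smooth. Its covariant derivative differs from $\sum\rho_i\,\mathrm{Hess}\,\phi_i'$ by terms bounded by the $C^1$ norms of the $\phi_i'-\phi_i$. So it is positive definite for a fine mollification, and Koszul's theorem applies. Finally, $\sqrt Q$ is $C^1$ and piecewise concave, hence concave.
\end{proof}

\section{Flats and Sheets}\label{flats}

This section puts a spline on a large part of $W$. The graph of an auxiliary map turns this spline, and all its local models, into subsets of one arrangement of hyperbolic spaces.

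Fix $W=\Omega^+/\Gamma$ and $W_0$ as in Theorem \ref{main}. Enlarge $W_0$ so that it is connected and carries $\pi_1W$, and enlarge $K$ so that $K\ne\Q$. If $\Gamma$ is trivial then $W_0$ embeds in any projective $n$-manifold, for instance a closed arithmetic hyperbolic one defined over $K$. So assume $\Gamma$ is infinite. \emph{Rational} will mean defined over $K$, and $u_+=\max(u,0)$.

Choose a rational basis $f_1,\dots,f_{n+1}$ of $V^*$, positive on $\overline\cC\setminus0$. An extreme point of $\cOmega$ has arbitrarily small neighborhoods cut off by hyperplanes. So there are rational $g_1,\dots,g_m\in V^*$ such that the closed \emph{caps} $\cOmega\cap\{g_k\le0\}$ lie in $\Omega^+$ and miss the preimage of $W_0$, and the translates of the sets $\{g_k<0\}$ cover $\Omega^+\setminus\Omega$.

Put $f_{n+1+k}=Ag_k$, where $A$ is a large integer. The group $\Gamma$ acts freely on $\cJ=\Gamma\times\{1,\dots,n+1+m\}$. For $j=(\gamma,i)$ set $f_j=f_i\circ\gamma^{-1}$, let $a_j=1$ if $i\le n+1$ and $a_j=0$ otherwise, and define
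$$\ell_j(x,t)=a_jt-f_j(x),\qquad (x,t)\in V\oplus\R.$$
Let $c\in K$ be large and positive, with all its other conjugates negative. For $x\in\cC$ define
$$Q(x)=\max_{t>0}\Big(ct^2-\sum_j\ell_j(x,t)_+^2\Big).$$
The sum is locally finite by (\ref{proper}) and proper discontinuity. The maximum is attained at the unique solution $t=t(x)$ of
\begin{equation}\label{crit}
\sum_{a_j=1}u_j=c,\qquad u_j=\big(1-f_j(x)/t\big)_+\in[0,1),
\end{equation}
and $t(x)$ is continuous. The set $\{Q>0\}$ is the projection of a convex cone in $\cC\times\R_+$. So it is the cone over a $\Gamma$-invariant convex domain $\Omega_W\subset\Omega$. The \emph{label} of a point of $\Omega_W$ is the pair $(S,J)$ with
$$S=\{j:\ell_j(x,t(x))>0\},\qquad J=\{j:\ell_j(x,t(x))=0\}.$$
Pairs that arise in this way are called \emph{basic labels}.

\begin{lemma}[choice of constants]\label{constants}
For suitable $c$ and $A$:
\begin{enumerate}
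\item $\Omega_W/\Gamma$ contains $W_0$ and is relatively compact in $\Int W$.
\item There are finitely many orbits of basic labels. The points with a given label form a relatively compact subset of $\Omega$.
\item If $(S,J)$ is basic, then $\sum_{j\in S}a_j>c$ and the $f_j$ with $j\in S$ span $V^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Q=Q_0-A^2h$, where $Q_0=t(x)^2\sum(u_j-u_j^2)>0$ and $h=\sum_{\gamma,k}(-g_k\circ\gamma^{-1})_+^2$. The function $h$ is continuous on the cone over $\Omega^+$. Its zero set projects to a compact subset of $\Int W$ containing $W_0$. Let $W_1\subset\Int W$ be a compact neighborhood of this subset.

Choose $c$ so large that $t(x)>f_1(x),\dots,f_{n+1}(x)$ on a compact set that projects onto $W_1$. By (\ref{crit}), $t(x)$ and hence $Q_0$ are bounded on unit vectors. So for large $A$ we have $Q<0$ outside $W_1$. This proves (1) and the spanning statement. The inequality in (3) follows from (\ref{crit}).

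Over a compact subset of $\Omega$ only finitely many $j$ occur in labels. Since $S$ is nonempty and $\Gamma$ acts freely on $\cJ$, this gives (2).
\end{proof}

A \emph{label} is a pair $(S\cup I,J')$, where $(S,J)$ is basic and $I,J'$ are disjoint subsets of $J$. Statement \ref{constants}(3) holds for all labels. Let $\bV$ be the vector space of triples $z=(x,t,y)$, where $y:\cJ\to\R$ has finite support and
$$ct=\sum a_jy_j.$$
It carries an action of $\Gamma$, the equivariant projection $\pi(z)=x$, and the invariant quadratic form
$$q(z)=ct^2-\sum y_j^2.$$
Each label gives a rational subspace
$$F_{S,J}=\{z\in\bV:\ y_j=\ell_j(z)\text{ for }j\in S,\quad y_j=0\text{ for }j\notin S,\quad \ell_j(z)=0\text{ for }j\in J\}.$$
Note that $F_{S,J}\subset F_{S\cup I,J'}$. For a subspace $F$ put $H_F=\{z\in F:q(z)=1,\ t>0\}$.

\begin{lemma}[the forms are admissible]\label{forms}
Let $F=F_{S,J}$.
\begin{enumerate}
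\item $\pi$ is injective on $F$.
\item $q|F$ has signature $(1,\dim F-1)$ and is negative definite on $\{t=0\}$. Its other Galois conjugates are negative definite.
\item For $z,z'\in F$ we have $q(z,z')=\sum y_jf_j(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x=0$ then $ct=t\sum_Sa_j$, so $t=0$ and $z=0$. If $t=0$ and $y=0$, then $f_j(x)=0$ for $j\in S$, so $z=0$. The same holds for the conjugates of $F$, where $c$ is negative. Also $F$ contains a vector $(x,t(x),(\ell_j)_+)$ with $q=Q(x)>0$. This proves (1) and (2). Finally,
$$q(z,z')=ctt'-\sum y_j\big(a_jt'-f_j(x')\big)=\sum y_jf_j(x').\qedhere$$
\end{proof}

Thus $H_F$ is a hyperbolic space. Since $K\neq\Q$, the form $q$ is nondegenerate on every rational subspace of $F$.

A \emph{type} is a triple $\theta=(S,J,\eps)$, where $(S,J)$ is a label and $\eps\in\{\pm1\}^J$. Write $F_\theta=F_{S,J}$. Let $T_\theta\subset\bV$ be the piecewise linear cone defined by
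$$y_j=\ell_j\ \ (j\in S),\qquad y_j=\eps_j(\eps_j\ell_j)_+\ \ (j\in J),\qquad y_j=0\ \ \text{otherwise}.$$
The sign $\eps_j$ selects the side of the wall $\ell_j=0$ on which $\ell_j^2$ is subtracted. The \emph{model sheets} are
$$Z_\theta=\{z\in T_\theta:q(z)=1,\ t>0\},\qquad Z_W=\{(x,t(x),(\ell_j)_+):x\in\cC,\ Q(x)=1\}.$$

Every point of a model sheet is given a type. A point of $Z_W$ with label $(S,J)$ has type $(S,J,+)$. A point $z\in Z_\theta$ has type $(S\cup I,J',\eps|J')$, where
$$I=\{j\in J:y_j\ne0\},\qquad J'=\{j\in J:\ell_j(z)=0\}.$$
Near a point of type $\theta'$, a model sheet coincides with $Z_{\theta'}$, and the types agree.

Recall that a \emph{PET} in a convex domain is a triangle with interior in the domain and sides in the boundary.

\begin{lemma}[model sheets]\label{models}
The projection $\pi$ maps each model sheet $Z$ homeomorphically onto the level set $\{Q_Z=1\}$ of a spline $Q_Z$. The spline is defined on the cone over a properly convex domain $\Omega_Z$ and tends to $0$ at the boundary of this cone. Moreover:
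\begin{enumerate}
\item The domain of $Z_\theta$ is strictly convex.
\item Some point of $\Omega_W$ lies in no PET. If $\Gamma$ is word hyperbolic, then $\Omega_W$ contains no PET.
\item Suppose $F\subset F_\theta$ and $g$ is an isometry of $H_F$. Extend $g$ to each $F_{S\cup I,\emptyset}$, $I\subset J$, by the identity on the orthogonal complement of $F$. The resulting map preserves $Z_\theta$ and its types, and is induced by a single element of $\SL(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$, and define $y$ from $(x,t)$ by the formulas for $T_\theta$. By \ref{constants}(3), the function $ct-\sum a_jy_j$ is piecewise linear in $t$ with negative slopes. So it has a unique zero, and $\pi:T_\theta\to V$ is a homeomorphism. The zero maximizes $ct^2-\sum y_j^2$. Hence $\pi(\R_+Z_\theta)$ is the projection of the convex cone $\{\sum y_j^2<ct^2,\ t>0\}$. It lies in the round cone given by the label $(S,\emptyset)$.

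The function $q\circ\pi^{-1}$ is piecewise quadratic. By \ref{forms}(3) its differential is $2\sum y_jf_j$, which is continuous. The boundary of the domain lies in finitely many ellipsoids, which proves (1).

Locally $Z_W$ agrees with the $Z_\theta$, so $Q$ is a spline on the cone over $\Omega_W$. By \ref{constants}(1) it is bounded there by a multiple of $\psi^2$. Thus it tends to $0$ at all boundary points, including those in $\partial\cC$.

The set $\Omega\cap\partial\Omega_W$ lies locally in finitely many ellipsoids. So a PET of $\Omega_W$ is a PET of $\Omega$, and by \ref{constants}(1) its vertices are outside $\Omega^+$. It therefore misses all translates of the closed caps. On a path from the preimage of $W_0$ to $\Omega^+\setminus\Omega$, the first point in one of these caps has $h=0$. This point lies in $\Omega_W$ and in no PET. With the Hilbert metric of $\Omega$, the set $\Omega_W$ is quasi-isometric to $\Gamma$, and a PET is a normed plane. This proves (2).

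For (3), the extension acts trivially modulo $F$, so it preserves $\ell_j$ for $j\in J$. By \ref{forms}(3), the image in $V$ of the orthogonal complement of $F$ does not depend on $I$.
\end{proof}

Every point of every $H_{F_{S,J}}$ has $y\ne0$. It follows that each of these spaces meets only finitely many others, and that $\Gamma$ permutes their hyperbolic subspaces freely. Choose a $\Gamma$-invariant family $\cF$ of rational subspaces of the $F_{S,J}$, called \emph{flats}, such that:
\begin{itemize}
\item there are finitely many orbits, each $H_F$ is nonempty, and each $F_{S,J}$ is a flat;
\item if $H_E$ meets $H_F$, then $E\cap F$ is a flat;
\item every flat properly contained in $F$ lies in a flat of codimension one in $F$.
\end{itemize}
To obtain $\cF$, work downwards by dimension, adding hyperplanes and then intersections.

Put $\cH=\bigcup H_F$. A \emph{cell} is a component of $H_F\setminus\bigcup_{E\subsetneq F}H_E$. Cells are convex, and the closure of a cell is a union of cells. Each model sheet is a closed union of cells, with constant type on each.

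The set $C(r)=\{z\in\cH:t\le r\}$ meets each $H_F$ in a compact round ball, possibly empty. Fix $r_0$ so large that the \emph{core} $C=C(r_0)$ meets every cell and contains a neighborhood of the part of $Z_W$ over $W_0$. Write $C_F=C\cap H_F$.

\section{Counting Sheets}\label{counting}

For a model sheet $Z$, let $m_Z(z,\theta)$ be $1$ if $z$ is a point of $Z$ of type $\theta$, and $0$ otherwise. For a basic label $\tau$ write $Z_\tau=Z_{(\tau,+)}$.

\begin{proposition}[gluing equation]\label{gram}
There are integers $e_\tau$, constant on $\Gamma$-orbits of basic labels, such that
$$m_{Z_W}=\sum_\tau e_\tau\,m_{Z_\tau}.$$
\end{proposition}

\begin{proof}
Let $P_\sigma$ be the set of points of $Z_W$ with label $\sigma$. It is a convex open subset of $H_{F_\sigma}$. By \ref{constants}(2) its closure lies in $Z_W$ and is a polyhedron with finitely many open faces, each of the form $P_\tau$. In this case write $\tau\le\sigma$. Let $T_\tau P_\sigma\subset H_{F_\sigma}$ be the intersection of the open half-spaces given by the facets containing $P_\tau$.

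If $w\in P_\tau$ and $z\in Z_\tau$, then for small $s>0$ the ray through $w+sz$ meets $Z_W$ at a point of the same type as $z$. So the types in $Z_\tau$ are the $(\sigma,+)$ with $\sigma\ge\tau$, and the points of that type form $T_\tau P_\sigma$. Put $|\tau|=\dim P_\tau$ and
$$e_\tau=\sum_{\rho\le\tau}(-1)^{|\tau|-|\rho|}.$$
We must prove the following version of the Brianchon--Gram relation on $H_{F_\sigma}$:
\begin{equation}\label{bg}
\mathbf 1_{P_\sigma}=\sum_{\tau\le\sigma}e_\tau\mathbf 1_{T_\tau P_\sigma}.
\end{equation}

Neither side changes when $z$ is moved slightly away from a point of $P_\sigma$. So assume $z$ is on no facet hyperplane. Sommerville's relation for polyhedral cones (see \cite{Sc}) says that
$$\sum_{\rho\le\tau\le\sigma}(-1)^{|\tau|}\mathbf 1_{T_\tau P_\sigma}(z)$$
equals $(-1)^{|\sigma|}$ if $z$ is beyond every facet containing $P_\rho$, and is $0$ otherwise. Thus the right side of (\ref{bg}) is the sum of $(-1)^{|\sigma|-|\rho|}$ over the $\rho$ with this property.

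The term $\rho=\sigma$ contributes $1$, and if $z\in P_\sigma$ there is no other. If $z\notin P_\sigma$, the other faces $P_\rho$ partition the set of points at which rays from $z$ enter $P_\sigma$. That set is an open cell of dimension $|\sigma|-1$. By additivity of the compactly supported Euler characteristic, these faces contribute $-1$.
\end{proof}

\section{Special Groups and Finite Covers}\label{special}

Here \emph{special} means word hyperbolic and isomorphic to the fundamental group of a compact special cube complex. Subgroups $P_1,\dots,P_s$ of $G$ form a \emph{malnormal family} if $P_i\cap gP_jg^{-1}\ne1$ implies $i=j$ and $g\in P_i$. We use three results.
\begin{itemize}
\item[(S1)] If a quadratic form over $K\ne\Q$ has signature $(1,d)$ and its other conjugates are definite, then its integral orthogonal group has a special subgroup of finite index. This subgroup is a torsion-free uniform lattice \cite{BHW,HW2}.
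\item[(S2)] A quasiconvex subgroup of a special group is special, is separable, and is a retract of a subgroup of finite index \cite{HW1}.
\item[(S3)] The closures of a malnormal family of quasiconvex subgroups of a special group $G$ form a malnormal family in the profinite completion $\widehat G$ \cite[\S3]{WZ}.
\end{itemize}

The next lemma says that covers of the $P_i$ of equal degree extend to $G$ after stabilization. Shepherd \cite{Sh} has related results for sufficiently deep regular covers. We need to treat arbitrary ones.

\begin{lemma}[stable extension]\label{burnside}
Suppose $P_1,\dots,P_s$ is a malnormal family of quasiconvex subgroups of a special group $G$. Let $A_i$ be a finite $P_i$-set, with $|A_i|$ independent of $i$. Then there are $k\ge1$ and finite $G$-sets $B,B'$ such that, for every $i$,
$$B'\cong kA_i\sqcup B\quad\text{as $P_i$-sets}.$$
\end{lemma}

\begin{proof}
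For a profinite group $\Pi$, let $\mathcal S(\Pi)$ be the set of conjugacy classes of closed subgroups. It is the inverse limit of the corresponding sets for the finite quotients, so it is a profinite space. A finite continuous $\Pi$-set $A$ gives the locally constant function $H\mapsto|A^H|$ on $\mathcal S(\Pi)$. Burnside's table of marks of a finite group is triangular with nonzero diagonal. Hence this function determines $A$, and every locally constant $\Q$-valued function is a rational combination of such functions.

By (S2), finite index subgroups of $P_i$ are separable in $G$. So $A_i$ is a continuous set for the closure $\overline P_i\subset\widehat G$. By (S3), the maps $\mathcal S(\overline P_i)\to\mathcal S(\widehat G)$ are embeddings, and their images meet only at the trivial subgroup. The functions given by the $A_i$ agree at that point. They therefore define a locally constant function on a closed subset of $\mathcal S(\widehat G)$, and it extends to a locally constant integer function on the whole space. A positive multiple of the extension is the difference of the functions of two finite $G$-sets $B'$ and $B$.
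\end{proof}

\section{Closing Up the Flats}\label{closing}

In this section each $H_F$ is replaced by a closed hyperbolic manifold $M_F$, in such a way that the arrangement is unchanged at any prescribed scale.

If $E\subset F$, an isometry of $H_E$ is extended to $H_F$ by the identity on the orthogonal complement. A \emph{system} is a $\Gamma$-equivariant choice of torsion-free discrete groups $\Lambda_F$ of rational isometries of $H_F$, for all flats up to some dimension, with $\Lambda_E\subset\Lambda_F$ whenever $E\subset F$. Put $M_F=H_F/\Lambda_F$.

The \emph{pieces} of $H_F$ are the subspaces $D=H_E$ with $E\subsetneq F$, for which $\Lambda_D=\Lambda_E$, and the ball $D=C_F$, for which $\Lambda_D=1$. The system is \emph{$R$-sparse} if, whenever translates $g_iD_i$ of pieces, with $g_i\in\Lambda_F$, all meet one ball of radius $R$, the cosets $g_i\Lambda_{D_i}$ have a common element. The system of trivial groups is $R$-sparse for every $R$.

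In a sparse system $M_E$ and $C_F$ embed in $M_F$. Furthermore $M_E\cap C_F=C_E$ and $M_E\cap M_{E'}=M_{E\cap E'}$, the last being empty if $H_E$ misses $H_{E'}$. Given $r$, if $R$ is large then $H_F\cap C(r)$ embeds in $M_F$ and meets no translates of pieces other than the pieces themselves.

A point $z\in H_E$, or its image in $M_E$, is \emph{$\rho$-conical} if the following holds for each $F\supset E$ in the system: the only translates of pieces that meet the $\rho$-ball about $z$ in $H_F$ are the $H_{E'}$ with $E'\supset E$. The union of these balls is then a cone with vertex $z$, called a \emph{conical ball}.

\begin{lemma}[core or cone]\label{cone}
For every function $\phi:[0,\infty)\to(0,\infty)$ there are $r,R$ and a bound on $s$ with the following property. In an $R$-sparse system, each $b\in M_F$ either lies in the image of $C(r)$, or is within distance $s$ of a $\phi(s)$-conical point of some $M_E\subset M_F$.
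\end{lemma}

\begin{proof}
First observe that if $z\in H_E$ is at bounded distance from a piece $D$ of $H_F$, where $F\supset E$ and $D\not\supset H_E$, then $z$ is at bounded distance from a piece of $H_E$. This is clear if $D=C_F$. If $D=H_{E'}$, then $q(z,\cdot)$ is bounded on a basis of $E^\perp+E'^\perp=(E\cap E')^\perp$. This subspace of $F$ is nondegenerate, so the component of $z$ in it is bounded. If $E\cap E'$ is a flat, then $z$ is near $H_{E\cap E'}$. Otherwise $E\cap E'$ is negative definite, and $q(z)=1$ forces $z$ to be bounded.

Now define $0=s_0<s_1<\dots<s_{n+1}$ so that $s_{i+1}-s_i$ exceeds both $\phi(s_i)$ and the bound which the observation gives for distance $\phi(s_i)$. Take $R$ larger than all $\phi(s_i)$. Start with $b_0=b$ and $E_0=F$, and suppose $b_i\in M_{E_i}$ is within $s_i$ of $b$.

If $b_i$ is within $s_{i+1}-s_i$ of $C_{E_i}$, then $b$ is at bounded distance from the core, and the first alternative holds. If it is that close to some $M_{E_{i+1}}\subsetneq M_{E_i}$, choose $b_{i+1}$ there and continue. The dimension drops, so this happens at most $n$ times.

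In the remaining case $b_i$ is $\phi(s_i)$-conical. Indeed, let $z\in H_{E_i}$ be a lift, and suppose a translate $gD$ of a piece in a larger flat is within $\phi(s_i)$ of $z$. By sparseness we may take $g\in\Lambda_{E_i}$. The observation applied to $g^{-1}z$ shows that $D\supset H_{E_i}$, and then $gD=D$.
\end{proof}

By a \emph{frame} in $H_F$ we mean either the union of all the pieces of $H_F$, or a set $\partial P\cup(P\cap C_F)$ with $P$ the closure of an open cell of $H_F$. A \emph{patch} is a nonempty intersection of a frame with a conical ball, or with $C(r)$ for some $r\ge r_0$.

\begin{lemma}[frames]\label{frames}
Patches are contractible. There is a constant $\kappa$ such that the path metric of every frame is at most the hyperbolic distance plus $\kappa$.
\end{lemma}

\begin{proof}
A frame is the union of finitely many closed cells and one compact convex set $D_0$, namely $C_F$ or $P\cap C_F$. Every nonempty intersection of these cells meets $D_0$. So the nerve of this cover is a cone, also after intersecting with $C(r)$. A patch in a conical ball is itself a cone. Hence patches are contractible.

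Let $x_1,x_2$ lie in members $A_1,A_2$ of the cover. A triangle with vertices $x_1,x_2$ and a point of $D_0$ is thin. So some $w\in[x_1,x_2]$ is at bounded distance from both $A_1$ and $A_2$. Apply \ref{cone} to the trivial system. Then $w$ is at bounded distance either from $D_0$, or from the vertex of a conical ball that meets $A_1$ and $A_2$. Such a vertex lies in $A_1\cap A_2$. In either case there is a path in the frame of the required length.
\end{proof}

Let $\Sigma$ be a compact connected space locally modelled on frames in $H_F$, with transition maps that are isometries of $H_F$. Say that $\Sigma$ is \emph{$L$-standard} if every point of $\Sigma$ is the image of a point $a$ under a map from a patch to $\Sigma$, where the patch contains the $L$-ball of its frame about $a$, and the map is a local isomorphism on that ball.

\begin{lemma}[local to global]\label{localglobal}
If $L$ is large and $\Sigma$ is $L$-standard, then the developing map $\widetilde\Sigma\to H_F$ is injective and is a quasi-isometric embedding. The constants do not depend on $\Sigma$ or $L$.
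\end{lemma}

\begin{proof}
Patches are simply connected, so they lift to $\widetilde\Sigma$. Hence a geodesic of length less than $L$ in $\widetilde\Sigma$ develops to a geodesic in an isometric copy of a frame. By \ref{frames}, every geodesic develops to an $L$-local $(1,\kappa)$-quasigeodesic. For large $L$ these are uniform quasigeodesics \cite[Ch.~3]{CDP}. Two points with the same image are therefore a bounded distance apart. So they lie in one patch, and are equal.
\end{proof}

Let $\Delta_F$ be the union of $C_F$ and the $M_E$ with $E\subsetneq F$, glued along the inclusions of the smaller $M_E$ and $C_E$. It depends only on the groups of the smaller flats.

\begin{proposition}[sparse lattices]\label{sparse}
For every $R$ there is an $R$-sparse system, defined on all flats, in which each $\Lambda_F$ is a special uniform lattice that retracts onto $\pi_1\Delta_F$.
\end{proposition}

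\begin{proof}
By \ref{forms} and (S1) we may choose special arithmetic lattices $\Lambda^0_F$, equivariantly. Working downwards by dimension and passing to finite index, arrange that $\Lambda_E^0\subset\Lambda^0_F$ whenever $E\subset F$.

We choose finite index subgroups $\Lambda_F\subset\Lambda^0_F$ by upward induction on dimension. The inductive statement is made for all $R$. So we may assume the smaller flats have an $R'$-sparse system, with $R'$ as large as we wish.

Given $L$, apply \ref{cone} with $\phi(s)=s+L+1$. It shows that $\Delta_F$ is $L$-standard when $R'$ is large. By \ref{localglobal}, the holonomy identifies $\pi_1\Delta_F$ with a quasiconvex subgroup $\Pi\subset\Lambda^0_F$ containing the $\Lambda_E$. It also identifies $\widetilde\Delta_F$ with the union of the $\Pi$-translates of the pieces.

If $L$ is large compared with $R$, the points of $\widetilde\Delta_F$ in any $R$-ball lie in the translate of a single patch by some $g\in\Pi$. The only lift of $D/\Lambda_D$ that meets this translate is $gD$. So the sparseness condition holds for elements of $\Pi$.

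Only finitely many double cosets $\Pi g\Pi\subset\Lambda^0_F$ have $d(g\widetilde\Delta_F,\widetilde\Delta_F)\le2R$. By (S2) there is a finite index subgroup $\Lambda_F\supset\Pi$ which retracts onto $\Pi$ and contains none of them except $\Pi$. It is $R$-sparse. Do this for one flat in each $\Gamma$-orbit.
\end{proof}

Fix such a system with $R$ large. Let $\cB$ be the union of the $M_F$, glued along the inclusions $M_E\subset M_F$. It contains $C$, and $\Gamma$ acts on it freely, properly and cocompactly.

Each $b\in\cB$ lies in a smallest $M_F$. A lift of $b$ to $H_F$ identifies a neighborhood of $b$ with an open subset of $\cH$. We call this identification a \emph{chart}. It is unique up to $\Lambda_F$.

A \emph{stratum} $X$ is a component of $M_F\setminus\bigcup_{E\subsetneq F}M_E$. Its completion is $\widehat X=\cX/G$, where $\cX\subset H_F$ is a closed convex polyhedron and $G$ is its stabilizer in $\Lambda_F$. The completion is compact, so $G$ is quasiconvex and hence special. Let $X_\partial\subset\widehat X$ be the preimage of $\Delta_F$. It is not empty.

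\begin{proposition}[strata]\label{strata}
If $R$ is large, then for every stratum $X$:
\begin{enumerate}
\item The components of $X_\partial$ are $\pi_1$-injective, and their groups form a malnormal family of quasiconvex subgroups of $G$.
\item Every connected finite cover of $\widehat X$ is a component of the pullback of a finite cover of $\cB$ that is trivial over $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cX_\partial\subset\cX$ be the preimage of $X_\partial$, and let $L$ be large. By \ref{cone}, for large $R$ every $L$-ball in $H_F$ can be translated by $\Lambda_F$ into a conical ball or into $C(r)$, and this region meets only untranslated pieces. There $\cX$ coincides with a closed cell, and $\cX_\partial$ with a patch.

So the components of $X_\partial$ are $L$-standard. By \ref{localglobal} the components of $\cX_\partial$ are simply connected and uniformly quasiconvex. Patches are connected, so distinct components are at least $L$ apart. The axis of a nontrivial element preserving two components would be uniformly close to both, which is impossible for large $L$. This proves (1).

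By (S2), every finite index subgroup of $G$ is the intersection of $G$ with a finite index subgroup of $\Lambda_F$. So for (2) it suffices to extend a finite cover of $M_F$ to $\cB$. Since $C\cap M_F$ is a ball, the cover extends trivially over $C$. Add the remaining $M_E$ in order of increasing dimension. Each is attached along $\Delta_E$, and the retraction $\Lambda_E\to\pi_1\Delta_E$ extends the cover over it.
\end{proof}

\section{Regluing}\label{regluing}

This section constructs the closed manifold. It is a space over $\cB$ whose local branches are model sheets.

Let $\cA\subset\cB$ be closed. A \emph{sheeting} over $\cA$ is a Hausdorff space $Y$ with a proper map $p:Y\to\cA$ and a type assigned to each point, subject to the following condition. If $u\in Y$ has type $\theta$, then $p(u)\in M_{F_\theta}$ and, in a chart at $p(u)$, the map $p$ takes a neighborhood of $u$ homeomorphically onto a neighborhood of $p(u)$ in $Z_\theta\cap\cA$, preserving types. By \ref{models}(3) the condition does not depend on the chart.

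The \emph{multiplicity} $m_Y(b,\theta)$ is the number of points of type $\theta$ over $b$. A sheeting is \emph{equivariant} if $\Gamma$ acts on it compatibly with $p$ and the types. If $C\subset\cA$, it is \emph{split} if its restriction to $C$ is a disjoint union of copies of sets $Z\cap C$, with $Z$ a model sheet.

\begin{lemma}[sheetings are convex]\label{convex}
If $Y$ is an equivariant sheeting over $\cB$, then $Y/\Gamma$ is a closed spline manifold with holonomy in $\SL(n+1,K)$.
\end{lemma}

\begin{proof}
Compose $p$ with a chart and with $\pi$. By \ref{models} this gives local homeomorphisms to $S^n$, each with a spline. The transition maps come from the groups $\Lambda_F$ and from $\Gamma$. By \ref{models}(3) they are rational elements of $\SL(V)$ that preserve the splines. The quotient is compact because $p$ is proper.
\end{proof}

\begin{lemma}[hybrids]\label{hybrid}
For every label $(S,J)$ there is a compact sheeting $N_{S,J}$ over $\cB$ whose restriction to $C$ is $\bigsqcup_\eps Z_{(S,J,\eps)}\cap C$. Over each point of $M_{F_{S,J}}$ it has exactly one point of each type $(S,J,\eps)$.
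\end{lemma}

\begin{proof}
Consider the map $\bigsqcup_\eps Z_{(S,J,\eps)}\to\cH$. Its image is the union of the $H_{F_{S\cup I,\emptyset}}$ with $I\subset J$. Let $z$ be a point of the image, and put $I=\{j\in J:y_j\ne0\}$ and $J'=\{j\in J:\ell_j(z)=0\}$. The condition $z\in Z_{(S,J,\eps)}$ determines $\eps_j$ for $j\notin J'$ and leaves it free for $j\in J'$. So over $z$ there is exactly one point of each type $(S\cup I,J',\eps')$, and there are no others.

This list depends only on the smallest flat containing $z$. Hence the copies of $\bigsqcup_\eps Z_{(S,J,\eps)}$ over the various charts of $\cB$ are identified on overlaps, in a unique way, by matching types. They glue to give $N_{S,J}$.
\end{proof}

When $J$ has one element, this construction cuts two arithmetic manifolds along a common hypersurface and glues them crosswise.

Suppose $\cA$ is the union of $C$ and a closed union of strata. Let $X$ be another stratum, whose frontier lies in $\cA$. A point $\xi\in X_\partial$ determines a point $b\in\cA$ and a local component of $X$ at $b$, which we call its \emph{sector}. Given a sheeting $Y$ over $\cA$ and a type $\theta$, let $Y^\theta$ be the set of pairs $(\xi,u)$ such that $p(u)=b$ and the model sheet at $u$ contains the sector of $\xi$, with type $\theta$ on it.

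\begin{lemma}[crossing a stratum]\label{crossing}
The map $Y^\theta\to X_\partial$ is a finite cover, whose degree at each point is determined by $m_Y$. Extensions of $Y$ over $\cA\cup X$ correspond to extensions of all the covers $Y^\theta$ over $\widehat X$.
\end{lemma}

\begin{proof}
Since $p$ is proper, the preimage of a small neighborhood of $b$ is a disjoint union of branches, one for each $u\in p^{-1}(b)$. The model sheet at $u$ is a closed union of cells. So it either misses the sector of $\xi$, or contains its closure and has constant type on it. Which of these happens depends only on the type of $u$. This proves the first statement.

Given extensions of the covers, attach each to $Y$ by $(\xi,u)\mapsto u$. This adds to the branch at $u$ exactly one copy of each sector of $X$ in its model sheet, so the result is a sheeting. Conversely, for a sheeting over $\cA\cup X$, the definition of $Y^\theta$ makes sense at all $\xi\in\widehat X$ and gives extensions of the covers. These constructions are inverse to each other.
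\end{proof}

\begin{theorem}[regluing]\label{reglue}
If $R$ is large, there is a split equivariant sheeting over $\cB$ that contains a $\Gamma$-invariant copy of $Z_W\cap C$.
\end{theorem}

\begin{proof}
Call an equivariant sheeting over $\cA$ \emph{balanced} if its multiplicity agrees on $\cA$ with that of some equivariant sheeting $N$ over all of $\cB$. We start with a balanced sheeting over $C$ and extend it one orbit of strata at a time.

Choose a positive integer $\mu\ge\max e_\tau$. Let $N$ consist of $\mu$ copies of $N_\tau$ for every basic label $\tau$. In the restriction of $N$ to $C$, change the number of copies of each $Z_\tau\cap C$ from $\mu$ to $\mu-e_\tau$, and add one copy of $Z_W\cap C$. By \ref{gram} the multiplicity is unchanged. So this sheeting over $C$ is split and balanced.

List the finitely many orbits of strata in order of increasing dimension. Suppose $Y$ is a split balanced sheeting over the union $\cA$ of $C$ and the earlier orbits, and let $X$ be a stratum in the next orbit. The covers $N^\theta$ extend over the connected space $\widehat X$. So by \ref{crossing}, each $Y^\theta$ has the same degree on all components of $X_\partial$.

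Only finitely many $Y^\theta$ are nonempty. For each of them, \ref{strata}(1) and \ref{burnside} give $k\ge1$ and finite covers $B_\theta,B_\theta'$ of $\widehat X$ with
\begin{equation}\label{stable}
B'_\theta|X_\partial\ \cong\ k\,Y^\theta\ \sqcup\ B_\theta|X_\partial .
\end{equation}
After taking multiples we may assume that $k$ is independent of $\theta$.

Let $\theta=(S,J,\eps)$. By \ref{hybrid}, the cover of $\widehat X$ of type $\theta$ in $N_{S,J}$ has degree one. For each component of $B_\theta$, pull back $N_{S,J}$ by a cover of $\cB$ given by \ref{strata}(2). Let $N'$ be the disjoint union of all $\Gamma$-translates of these pullbacks, for all $\theta$. Then $N'$ is a split equivariant sheeting over $\cB$, and its cover of $\widehat X$ of type $\theta$ has the form $B_\theta\sqcup B''_\theta$.

Replace $Y$ by $kY\sqcup N'|\cA$. By (\ref{stable}), its cover of $X_\partial$ of type $\theta$ extends to the cover $B'_\theta\sqcup B''_\theta$ of $\widehat X$. If $Y^\theta$ was empty, use the extension given by $N'$. By \ref{crossing} the new sheeting extends over $X$. The stabilizer of $X$ in $\Gamma$ is trivial, so it extends equivariantly over $\Gamma X$. The extension is split. Comparing degrees over $X_\partial$ shows that it has the multiplicity of $kN\sqcup N'$, so it is balanced.

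After finitely many steps $\cA=\cB$. No step removes anything over $C$.
\end{proof}

Let $Y$ be this sheeting. Then $Y/\Gamma$ contains a projective copy of a neighborhood of $W_0$. Let $M$ be the component containing $W_0$. By \ref{convex} and \ref{koszul} it is a closed properly convex manifold. Since $W_0$ carries $\pi_1W$, the holonomy group of $M$ contains $\Gamma$. This proves the embedding statement and part (1) of Theorem \ref{main}.

\section{Strict Convexity}\label{triangles}

It remains to control the PETs of $M$. They can only occur where a model sheet has one, because $M$ agrees with the model sheets on large regions.

\begin{lemma}[triangles persist]\label{persist}
Suppose $Z$ is a model sheet and $D\subset\Omega_Z$ is a compact set that meets no PET. Then there is a compact convex neighborhood $D'\subset\Omega_Z$ of $D$ with the following property. If $\Omega'\supset D'$ is the universal cover of a closed spline manifold whose spline equals $Q_Z$ over $D'$, then no PET of $\Omega'$ meets $D$.
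\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\Omega_k$ for sets $D'_k$ that exhaust $\Omega_Z$. By \ref{koszul}, if $x$ lies over the interior of $D'_k$, then $dQ_Z(x)$ is positive on the cone over $\Omega_k$.

Suppose $v$ is not in the closed cone over $\Omega_Z$. A ray in direction $v$ from a point of the cone leaves the cone, and $Q_Z$ tends to $0$ as it does so. Thus $dQ_Z(x)v<0$ for some $x$. It follows that $\overline{\Omega}_k\to\overline{\Omega}_Z$.

A subsequence of the PETs converges to a possibly degenerate triangle that meets $D$ and has its sides in $\partial\Omega_Z$. A degenerate triangle is the union of its sides. So the limit is a PET that meets $D$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Given $r'$, if $R$ is large then $C(r')$ embeds in $\cB$. We claim that over it $Y$ is a disjoint union of sets $Z\cap C(r')$. This holds over $C$. Add the cells one at a time, as in \ref{crossing}. Each closed cell meets $C(r')$ in a convex set, attached along a patch, which is connected by \ref{frames}. So the extension of each cover is unique, and the claim follows. In the same way, starting from the vertex $z$, the pullback of $Y$ to a conical ball is a disjoint union of balls about $z$ in sheets $Z_\theta$ with $z\in H_{F_\theta}$.

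By \ref{models}(1), Lemma \ref{persist} applies to the ball $D$ of radius $s$ about such a point $z$ in $Z_\theta$. Choose $\phi(s)$ so that the ball of radius $\phi(s)$ contains $D'$. By \ref{models}(3), and because there are finitely many orbits of types, $\phi$ can be chosen independent of $z$ and $\theta$. Apply \ref{cone} with this $\phi$. We obtain $r$ such that, for all large $R$, every point of $M$ in the image of a PET lies over $C(r)$.

Suppose $\Gamma$ is word hyperbolic. By \ref{models} no model sheet has a PET. Modulo $\Gamma$ there are finitely many model sheets, and their intersections with $C(r)$ are compact modulo $\Gamma$. Apply \ref{persist} to finitely many compact sets whose translates cover these intersections. Choose $r'$ so that $C(r')$ contains the resulting sets $D'$, and then take $R$ large. Then $\widetilde M$ contains no PET, so $M$ is strictly convex by \cite{B1}; see also \cite[\S11]{CLT}. This proves (2).

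In general, apply \ref{persist} to the point of $\Omega_W$ given by \ref{models}(2). For large $R$, some point of $\widetilde M$ lies in no PET. In a reducible domain, or a symmetric domain of higher rank, every point lies in a PET. So $\widetilde M$ is irreducible, and is either an ellipsoid or not symmetric. In the second case the holonomy is Zariski dense, by Benoist \cite{B2}. This proves (3).
\end{proof}

\section{Subgroups and Hypersurfaces}\label{examples}

We use two results from \cite{DGK}, and as before a projective group is identified with its lift that preserves the cone. First, an infinite torsion-free convex cocompact group is the holonomy group of a compact properly convex manifold with strictly convex, possibly empty, boundary (Theorem 1.20 there). Second, a projective Anosov group that preserves a properly convex domain is convex cocompact (Theorem 1.4 there; see also \cite{Zi}). Corollary \ref{cc} follows from the first result and Theorem \ref{main}, since there is nothing to prove if the boundary is empty.

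\begin{proof}[Proof of Corollary \ref{anosov}]
Suppose $\rho$ is Anosov for the stabilizer of a $k$-plane. The symmetric square of $\bigwedge^k\rho$ is projective Anosov, is defined over $K$, and preserves the cone of positive definite forms. Its kernel is finite, hence trivial. So its image is a hyperbolic convex cocompact group. By Theorem \ref{main}, or by \cite{B1} if the boundary is empty, it lies in the holonomy group of a closed strictly convex manifold $M$. An Anosov subgroup is undistorted in the ambient Lie group, and hence in the hyperbolic group $\pi_1M$. So it is quasiconvex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kazhdan}]
Consider the Hermitian form $|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ over the quaternions with coefficients in $\mathbb Z[\sqrt2]$. A torsion-free finite index subgroup $\Gamma$ of its unitary group is a uniform lattice in $Sp(2,1)$, and has property (T).

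Let $\Gamma$ act by $X\mapsto gXg^*$ on the $15$-dimensional space of Hermitian $3\times3$ quaternionic matrices. This action is defined over $\Q(\sqrt2)$ and preserves the positive definite cone. If $g$ has singular values $e^s,1,e^{-s}$, then the first two singular values of its action are $e^{2s}$ and $e^s$. So the action is projective Anosov. It remains so after adding a trivial summand $\R^{n-14}$, and the sum preserves the properly convex cone $\{(X,v):|v|<\psi(X)\}$. Now apply Theorem \ref{main} as in the last proof.

A group with property (T) has bounded orbits in every real hyperbolic space, and in every CAT(0) cube complex \cite{NR}. This gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geodesic}]
Let $\cC\subset\R^n$ be the cone over $\widetilde N$, and let $\Omega^+$ be the set of rays in
$$\{(x,v)\in\cC\times\R:|v|\le\psi(x)\}.$$
The level sets of $\psi$ are strictly convex. So $W=\Omega^+/\pi_1N\cong N\times[-1,1]$ has strictly convex boundary. It contains $N$ as the hypersurface $v=0$. If $N$ is strictly convex then $\pi_1N$ is word hyperbolic \cite{B1}. The first statement now follows from Theorem \ref{main}.

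For the second, take a central division algebra of degree $3$ over $\Q$. It is split by a cyclic cubic field $K$, which is totally real. The elements of norm one in an order form a uniform lattice of $\SL(3,\R)$ contained in $\SL(3,K)$. A torsion-free subgroup of finite index divides the domain of positive definite forms in $\R P^5$. Take $N$ to be the quotient. The closed $6$-manifold containing $N$ is not hyperbolic, so its holonomy is Zariski dense by Theorem \ref{main}(3).
\end{proof}

\end{document}
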